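\documentclass{amsart}
\usepackage{latexsym, amssymb, amsfonts, amsmath}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathrm{M}}
\newcommand{\C}{\mathrm{C}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\e}{\epsilon}

\newtheorem{thrm}{Theorem}[section]
\newtheorem{lemma}[thrm]{Lemma}
\newtheorem{cor}[thrm]{Corollary}
\newtheorem{prop}[thrm]{Proposition}

\theoremstyle{definition}
\newtheorem{defn}[thrm]{Definition}

\begin{document}

\title[Stable rank one and crossed products]{Stable rank one and simple crossed products by the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 46L55; secondary 46L05, 46L80.}

\keywords{Crossed products, stable rank, cancellation of projections}

\begin{abstract}
We construct a simple separable unital C$^*$-algebra of stable rank one, and an
automorphism of it, whose crossed product is simple and stably finite but does
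not have cancellation of projections. Thus stable rank one does not pass to
simple crossed products by the integers. We then give a comparison condition on
the automorphism under which it does pass. The condition is automatic if the
algebra has the corona factorization property or the automorphism is
approximately inner, and no Rokhlin property is needed.
\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be a unital C$^*$-algebra and let $\alpha$ be an automorphism of $A$.
The crossed product $A \rtimes_\alpha \Z$ is generated by $A$ and a unitary $u$ with
\[
uau^* = \alpha(a), \ \ a \in A.
\]
We call $\alpha$ {\it aperiodic} if none of its nonzero powers is inner. The algebra
$A$ has {\it stable rank one} if its invertible elements are dense. In the paper
which introduced stable rank, Rieffel proved that
\begin{equation}\label{rieffel}
\mathrm{sr}(A \rtimes_\alpha \Z) \leq \mathrm{sr}(A)+1
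\end{equation}
(\cite[Theorem 7.1]{Ri}). If $A$ has stable rank one, this leaves two possible values,
and the larger is attained by non-simple crossed products such as $\C(\mathbb{T}^2)$.
If $A$ is simple and $\alpha$ is aperiodic, then the crossed product is simple
(\cite{Ki}). Must it have stable rank one?

Much evidence points to a positive answer. The irrational rotation algebras have
stable rank one (\cite{Pu}), as does the crossed product by any minimal homeomorphism
of an infinite compact metric space (\cite{AL}; see also \cite{LN}, \cite{BGK}). For simple
$A$ of stable rank one, Osaka and Phillips gave a positive answer when $A$ has real rank
zero, traces determine the order on its projections, and $\alpha$ has the tracial
Rokhlin property (\cite{OP}). Jeong, Osaka, Phillips and Teruya showed that the crossed
product at least has cancellation of projections if $A$ has property (SP) and $\alpha$
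is aperiodic and acts trivially on $\mathrm{K}_0(A)$ (\cite{JOPT}). To our knowledge the general
question has remained open, for stable rank one and for cancellation alike.

We show here that the answer is negative in both cases, even when $A$ has property (SP)
(Theorem \ref{main}). In our example there is a nonzero projection whose translates under
$\alpha$, each used once, never add up to dominate the unit. We also show that every
counterexample must contain a positive element with this defect (Theorem \ref{stable}).
In particular, the answer is positive for all algebras with finite radius of comparison,
and the cancellation theorem of \cite{JOPT} can be improved to stable rank one.

The construction rests on the idea with which Elliott, Ho and Toms proved that simple
unital AH algebras with diagonal maps have stable rank one (\cite{EHT}): a single zero block
makes a block diagonal matrix a limit of invertibles, however many other blocks there
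are and whatever the dimension of the base space. We use the freedom in the number
of blocks to twist a diagonal map by a torsion line bundle. This hides the point
evaluations from the Euler class. Our example is built from full free products, and we
do not know whether there is a nuclear one.

\section{Preliminaries}

\subsection{Basic notation}\label{notation}
All homomorphisms and representations are unital and $*$-preserving, and are applied
to matrices entrywise. A projection {\it over} $A$ is a projection in some $\M_k(A)$.
We write $\precsim$ for Cuntz subequivalence, which for projections is
Murray--von Neumann subequivalence. A projection over $A$ is {\it full} if the sum of
finitely many copies of it dominates $1$. {\it Property} (SP) means that every nonzero
hereditary subalgebra contains a nonzero projection.

For $t>0$ let $f_t$ be the function which is $0$ on $[0,t/2]$, $1$ on $[t,\infty)$, and
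linear in between; thus $f_tf_{2t}=f_{2t}$. We use the following facts about positive
elements $a,b$ of a C$^*$-algebra $B$ (\cite[Section 2]{Ro2}). If $\|a-b\|<\e$, then
$(a-\e)_+ \precsim b$. If $a \precsim b$ and $t>0$, then $f_t(a)=z^*z$ for some
$z \in \overline{bB}$. If $a \precsim b$ and $a$ is a projection, then $a=x^*bx$ for some $x$.

In a unital C$^*$-algebra, $w|a|$ is a limit of invertibles for every element $a$ and unitary $w$.
Conversely, if $a$ is a limit of invertibles and $\e>0$, then $\|a-w|a|\,\| \leq \e$
for some unitary $w$.

\subsection{Aperiodic automorphisms}
Let $\mathbb{E}:A \rtimes_\alpha \Z \to A$ denote the canonical faithful conditional
expectation. The next proposition collects known results.

\begin{prop}\label{known}
Let $A$ be a simple separable unital C$^*$-algebra of stable rank one, let $\alpha$ be
aperiodic, and put $B=A \rtimes_\alpha \Z$. Then $B$ is simple and stably finite, and
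every nonzero $b \in B_+$ satisfies $a \precsim b$ for some nonzero $a \in A_+$.
\end{prop}

\begin{proof}
Simplicity is \cite[Theorem 3.1]{Ki}. A simple unital infinite C$^*$-algebra contains two
isometries with orthogonal ranges (\cite{Cu}), and so has infinite stable rank
(\cite[Proposition 6.5]{Ri}). Applying (\ref{rieffel}) to $\M_n(A)$ shows that $\M_n(B)$ is finite.
Finally, let $0<\e<\|\mathbb{E}(b)\|/2$. By \cite[Lemma 3.2]{Ki}, applied to a polynomial in $u$ and $u^*$
close to $b$, there is a positive contraction $x \in A$ with
\[
\|x\mathbb{E}(b)x\|>\|\mathbb{E}(b)\|-\e \ \ \textrm{ and } \ \ \|xbx-x\mathbb{E}(b)x\|<\e.
\]
Take $a=(x\mathbb{E}(b)x-\e)_+$.
\end{proof}

\subsection{Euler projections}
A {\it building block} is an algebra $D=\M_n(\C(Y))$, where $Y$ is a connected finite
CW-complex. Every nonzero projection over $D$ is full. We call a projection $e$ over $D$
{\it Euler} if the top Chern class of its range bundle is nonzero in
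$\mathrm{H}^*(Y;\Z/2)$. (The zero projection is Euler, its top Chern class being $1$.) Such a
bundle has no nowhere vanishing section, so
\begin{equation}\label{nounit}
1 \not\precsim e \ \textrm{ whenever $e$ is Euler.}
\end{equation}
By the K\"unneth theorem, a direct sum of Euler projections pulled back from distinct
factors of a product space is Euler. This use of Euler classes is due to Villadsen
(\cite{Vi1}, \cite{Vi2}).

\subsection{Twisted diagonal maps}
We need \cite[Lemma 4.2]{EHT} in the following form. The passage through nilpotent elements
goes back to \cite{Ro1}.

\begin{lemma}\label{eht}
For any elements $x_1,\ldots,x_S$ of a unital C$^*$-algebra $R$, the matrix
$\diag(0,x_1,\ldots,x_S)$ is a limit of invertibles in $\M_{S+1}(R)$.
\end{lemma}

\begin{proof}
A cyclic permutation of the rows makes the matrix strictly upper triangular. Adding any
nonzero scalar to the result makes it invertible.
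\end{proof}

\begin{lemma}\label{twist}
Let $F$ be a unital C$^*$-algebra, $e$ a projection over $F$, and
$\pi:F \to \M_n(\C(Y))$ a homomorphism to a building block such that $\pi(e)$ is Euler.
Let $\sigma:F \to \M_m$ be a representation. For $S \geq 1$ define
$\pi_S:F \to \M_{n(S+m)}(\C(Y^S))$ by
\[
\pi_S(x)(y_1,\ldots,y_S)=\diag\big(\pi(x)(y_1),\ldots,\pi(x)(y_S),
\underbrace{\sigma(x),\ldots,\sigma(x)}_{n}\big).
\]
Then, for some $S$, there is an injective homomorphism $\theta$ from
$\M_{n(S+m)}(\C(Y^S))$ to a building block such that $\theta(\pi_S(e))$ is Euler.
\end{lemma}

\begin{proof}
Put $J=n \cdot \mathrm{rank}\,\sigma(e)$; this number does not depend on $S$. Let $\Gamma$ be the
complexification of the tautological line bundle over $\mathbb{RP}^{2J}$, and let $\xi$ be
$c_1(\Gamma)$ modulo $2$. Then $\xi$ is the square of the first Stiefel--Whitney class of the
tautological bundle, so $\xi^J \neq 0$ and $\xi^{J+1}=0$. The reduced complex K-group of
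$\mathbb{RP}^{2J}$ is finite, and stably trivial bundles of large rank are trivial. Hence
$\mathbb{C}^K \otimes \Gamma$ is trivial for some $K \geq 1$. Choose $S$ so that $K$ divides
$S+m$, and put $N=n(S+m)$ and $Y'=Y^S \times \mathbb{RP}^{2J}$.

The algebra $\M_N(\C(Y^S))$ acts on the first tensor factor of the bundle
$\mathbb{C}^N \otimes \Gamma$ over $Y'$. A unitary trivialisation of this bundle turns the action
into an injective homomorphism $\theta:\M_N(\C(Y^S)) \to \M_N(\C(Y'))$, which tensors the range of every
projection with $\Gamma$. The range of $\pi_S(e)$ is $E \oplus \mathbb{C}^J$, where the top Chern
class $c(E)$ is nonzero modulo $2$. The top Chern class of $(E \oplus \mathbb{C}^J) \otimes \Gamma$
modulo $2$ therefore has the form
\[
(c(E)+\xi\eta)\,\xi^J=c(E)\,\xi^J,
\]
and this is nonzero by the K\"unneth theorem.
\end{proof}

\begin{cor}\label{invert}
Let $D$ be a building block, $e$ an Euler projection over $D$, and $a \in \M_k(D)$. There is a
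homomorphism $\phi$ from $D$ to a building block such that $\phi(e)$ is Euler and $\phi(a)$ is a
limit of invertibles.
\end{cor}

\begin{proof}
Write $D=\M_n(\C(Y))$. If $a$ is invertible, take $\phi=\mathrm{id}$. Otherwise $a(y_0)$ is singular for some
$y_0 \in Y$. Apply Lemma \ref{twist} with $F=D$, $\pi=\mathrm{id}$, and $\sigma$ the sum of $k$
copies of evaluation at $y_0$. Up to a permutation of the basis, $\pi_S(a)$ is the direct sum of
$S$ blocks of size $kn$ and $kn$ copies of $a(y_0)$. These copies form a constant matrix whose kernel
has dimension at least $kn$. After multiplication on both sides by constant invertibles, $\pi_S(a)$
is thus the direct sum of a constant matrix and
\[
\diag(0_{kn},a(y_1),\ldots,a(y_S)).
\]
By Lemma \ref{eht} it is a limit of invertibles. Take $\phi=\theta \circ \pi_S$.
\end{proof}

\begin{cor}\label{detect}
Let $F$, $e$, $\pi$ and $\sigma$ be as in Lemma \ref{twist}, and let $c \in \M_k(F)_+$ satisfy
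$\sigma(c) \neq 0$. There is a homomorphism $\pi'$ from $F$ to a building block such that $\pi'(e)$ is
Euler and $\pi'(c)$ dominates a full projection.
\end{cor}

\begin{proof}
Take $\pi'=\theta \circ \pi_S$. The element $\pi_S(c)$ has the nonzero constant matrix $\sigma(c)$
as a direct summand, and so dominates a nonzero projection.
\end{proof}

\subsection{Towers}
Let $C$ be the universal unital C$^*$-algebra generated by projections $r_j$, $j \in \Z$, such that
\[
r_jr_{j+1}=r_{j+1}r_j, \ \ j \in \Z.
\]
Let $\beta$ be the automorphism with $\beta(r_j)=r_{j+1}$. Every assignment of zeros and ones to the
$r_j$ defines a character of $C$.

\begin{defn}\label{tower}
A {\it tower} is a finite sequence $C=F_0 \to F_1 \to \cdots \to F_T$ of unital C$^*$-algebras with
automorphisms, all denoted by $\beta$, in which each $F_t$ is obtained from $F_{t-1}$ by a step of one of
two kinds.
\begin{enumerate}
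\item[(i)] In a {\it free step} we choose a building block $D_t$ and an Euler projection $e_t$ over it.
Then $F_t$ is the unital full free product of $F_{t-1}$ and copies $D_{t,j}$ of $D_t$, $j \in \Z$.
\item[(ii)] In a {\it polar step} we choose a local element $a_t \in \M_k(F_{t-1})$, for some $k$, and a
tolerance $\e_t>0$. Then $F_t$ is the universal C$^*$-algebra generated by a unital image of $F_{t-1}$ and the
entries of unitary $k \times k$ matrices $w_{t,j}$, $j \in \Z$, subject to
\begin{equation}\label{polar}
\big\|\,\beta^j(a_t)-w_{t,j}|\beta^j(a_t)|\,\big\| \leq \e_t.
\end{equation}
\end{enumerate}
In both cases $\beta$ is extended by shifting $j$ to $j+1$. The {\it cell} $(t,j)$ consists of $r_j$ if $t=0$,
of $D_{t,j}$ if step $t$ is free, and of the entries of $w_{t,j}$ if step $t$ is polar. A matrix is
{\it supported} on a set of cells if its entries lie in the unital $*$-algebra which they generate, and is
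{\it local} if it is supported on a finite set.
\end{defn}

We refer to $F=F_T$ itself as the tower. We suppress the maps $F_{t-1} \to F_t$ from the notation, but
never assume that they are injective. A tower is separable, and its local elements are dense.
A homomorphism on $F$ is the same thing as a homomorphism on $C$, a homomorphism on each $D_{t,j}$, and a choice
of unitaries satisfying (\ref{polar}).

For each polar step we fix a finite set of earlier cells on which $a_t$ is supported, and say that $(t,j)$
{\it depends} on the translates of these cells by $j$. A set of cells is {\it saturated} if it contains all the
cells on which its members depend. Dependence lowers $t$, so every finite set of cells lies in a finite
saturated set.

Let $e_{t,j}$ be the copy of $e_t$ over $D_{t,j}$. For a finite set $I \subseteq \Z$ put
\[
e_F(I)=\bigoplus_{t \ \mathrm{free}} \ \bigoplus_{j \in I} e_{t,j}, \qquad
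g_F(I)=e_F(I) \oplus \bigoplus_{j \in I} r_j.
\]

\section{The Main Theorem}

We will construct a simple algebra $A$ of stable rank one, an automorphism $\alpha$, and an equivariant map
$C \to A$. We first explain what is required of them. Consider the projections
\[
p=r_1(1-r_0), \qquad q=r_0(1-r_1).
\]
In the crossed product, $r_1=r_0r_1+p$ is equivalent to $r_0=r_0r_1+q$. Cancellation would make $p$ equivalent
to $q$, and then finitely many distinct translates of $q$ would together dominate $p$ in $A$. In $C$ this is
prevented by the character
\begin{equation}\label{step}
\chi(r_j)=0 \ \ (j \leq 0), \qquad \chi(r_j)=1 \ \ (j \geq 1),
\end{equation}
which is $1$ on $p$ and $0$ on every translate of $q$. Obstructions of this kind are familiar for
non-minimal zero-dimensional systems (cf. \cite{Po}).

We have to keep the obstruction while making the algebra simple and of stable rank one. Polar steps take
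care of the stable rank. For simplicity we must add further representations, on which $q$ no longer
vanishes. We arrange that in these the translates of $q$ add up to an Euler projection. R\o rdam used
infinite sums of this kind in \cite{Ro3} and \cite{Ro4}. To stay equivariant, we cut $\Z$ into intervals of
length $Q$, represent each interval in its own copy of a building block, and take the direct sum over the $Q$
positions of the cuts. (Compare the periodically repeated blocks in \cite{GK}.)

The first point is that polar steps do no harm.

\begin{lemma}\label{rep}
Let $F$ be a tower, $I \subseteq \Z$ a finite set, and $\chi$ a character of $C$. There is a homomorphism
$\pi$ from $F$ to a building block such that $\pi(x)=\chi(x)1$ for $x \in C$ and $\pi(e_F(I))$ is Euler.
\end{lemma}

\begin{proof}
For each free step write $D_t=\M_{n_t}(\C(Y_t))$. Put
\[
n=\prod_{t \ \mathrm{free}} n_t, \qquad Y=\prod_{t \ \mathrm{free}} \ \prod_{j \in I} Y_t^{\,n/n_t},
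\qquad D=\M_n(\C(Y)).
\]
Map $C$ to $D$ by $\chi$. For $j \in I$, map $D_{t,j}$ to $D$ diagonally, using the $n/n_t$ coordinates
of $Y$ which belong to $(t,j)$. For $j \notin I$, use $n/n_t$ copies of a point evaluation. The image of
$e_F(I)$ is Euler. Moreover, all but finitely many of the cells treated so far are mapped into one
finite-dimensional unital subalgebra $M$ of $D$, namely the constants.

We treat the polar steps in increasing order, preserving these two properties. At step $t$ the choices already
made define a homomorphism $\pi:F_{t-1} \to D$. Since $a_t$ is local, $\pi(\beta^j(a_t))$ lies in $\M_k(M)$ for
all but finitely many $j$. For these $j$, choose a unitary in $\M_k(M)$ which satisfies (\ref{polar}).
Apply Corollary \ref{invert} to the remaining $j$, one after another. Each time, compose all the maps chosen
so far with $\phi$, and replace $M$ by $\phi(M)$. The image of $e_F(I)$ stays Euler, and limits of invertibles
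stay so. In the end each of the remaining elements $\pi(\beta^j(a_t))$ is a limit of invertibles, and we may choose
unitaries satisfying (\ref{polar}) for these finitely many $j$ as well.
\end{proof}

The next theorem provides the connecting maps.

\begin{thrm}\label{connect}
Let $F$ be a tower, and let $c \in \M_k(F)_+$ be nonzero in some finite-dimensional representation. There are
a tower $F'$, obtained from $F$ by further steps, an integer $Q \geq 1$, and homomorphisms $\psi_s:F \to F'$,
$s \in \Z/Q$, with the following properties:
\begin{enumerate}
\item[(i)] $\psi_s \circ \beta=\beta \circ \psi_{s-1}$, and $\psi_s$ takes local elements to local elements;
\item[(ii)] for some $s$, $\psi_s(c)$ dominates a full projection;
\item[(iii)] for every finite $I \subseteq \Z$ there is a finite $I' \subseteq \Z$ such that
\[
e_F(I) \oplus \bigoplus_{s \in \Z/Q} \psi_s(g_F(I)) \precsim e_{F'}(I').
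\]
\end{enumerate}
\end{thrm}

\begin{proof}
Let $\sigma$ be a finite-dimensional representation with $\delta:=\|\sigma(c)\|/2>0$. Choose a local positive
element $c'$ with $\|c-c'\|<\delta$, and put $c''=(c'-\delta)_+$. Then $c'' \precsim c$ and $\sigma(c'') \neq 0$.
Let $W$ be a finite saturated set of cells on which $c'$ is supported. In the presence of (i), property (ii) is
unchanged when $c$ is replaced by a translate. We may therefore assume that there is $Q \geq 2$ such that
\begin{equation}\label{window}
1 \leq i \leq Q-1 \ \textrm{ for all } (t,i) \in W.
\end{equation}

Put $I_0=\{0,\ldots,Q-1\}$. Apply Lemma \ref{rep} to $I_0$ and the character which kills every $r_j$. The image of
$g_F(I_0)$ is then Euler. By Corollary \ref{detect} there are a building block $D$ and a homomorphism $\pi:F \to D$
such that $e:=\pi(g_F(I_0))$ is Euler and $\pi(c'')$ dominates a full projection. Extend $F$ by the free step with
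data $(D,e)$, and let $\iota_j$ be the map of $D$ onto its $j^{\mathrm{th}}$ copy. This is the only free step that
we add.

We now define a homomorphism $\psi$ on $F_0,F_1,\ldots,F_T$ in turn, adding polar steps to the target as needed.
It will commute with $\beta^Q$ and take local elements to local elements. Write $j=lQ+i$ with $i \in I_0$, and
define $\psi$ on the cell $(t,j)$ as follows.
\begin{itemize}
\item[(a)] If $(t,i) \in W$, or if step $t$ is free, use $\iota_{lQ} \circ \pi \circ \beta^{-lQ}$.
\item[(b)] If $t=0$ and $(0,i) \notin W$, put $\psi(r_j)=0$.
\item[(c)] If step $t$ is polar and $(t,i) \notin W$, add to the target one polar step, with the local element
$\psi(\beta^i(a_t))$ and the tolerance $\e_t$. If $w'_m$, $m \in \Z$, are its unitaries, put
$\psi(w_{t,lQ+i})=w'_{lQ}$ for all $l$.
\end{itemize}

Let us check the relations. If $Q$ divides $j+1$, then $\psi(r_{j+1})=0$ by (\ref{window}). Otherwise, either one of
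$\psi(r_j)$ and $\psi(r_{j+1})$ is zero, or they are the images of $r_j$ and $r_{j+1}$ under a single homomorphism.
So they commute in every case. Now let step $t$ be polar. If $(t,i) \in W$, then $\beta^i(a_t)$ is supported on $W$,
where $\psi$ agrees with $\iota_0 \circ \pi$. Thus (\ref{polar}) is preserved for $j=i$, and hence for all $j=lQ+i$.
If $(t,i) \notin W$, then (\ref{polar}) is preserved by the choice of $w'_{lQ}$, since
$\psi(\beta^{j}(a_t))=\beta^{lQ}(\psi(\beta^i(a_t)))$.

After finitely many added steps we have a tower $F'$ and a homomorphism $\psi:F \to F'$. Put
\[
\psi_s=\beta^s \circ \psi \circ \beta^{-s}.
\]
This depends only on $s$ modulo $Q$, and (i) holds. Since $c'$ is supported on $W$, we have
$\iota_0(\pi(c''))=\psi(c'') \precsim \psi(c)$, which gives (ii).

For (iii), observe that (a) and (b) give
\[
\psi(g_F(lQ+I_0)) \precsim \iota_{lQ}(e), \ \ l \in \Z.
\]
So, for $0 \leq s<Q$, the projection $\psi_s(g_F(I))=\beta^s(\psi(g_F(I-s)))$ is dominated by a finite direct sum of
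projections $\iota_{lQ+s}(e)$ with distinct $l$. Different values of $s$ use different copies of $D$. As
\[
e_{F'}(I')=e_F(I') \oplus \bigoplus_{j \in I'} \iota_j(e),
\]
any sufficiently large $I'$ will do.
\end{proof}

We can now assemble the example.

\begin{thrm}\label{main}
There are a simple separable unital C$^*$-algebra $A$, with stable rank one and property {\rm (SP)}, and an
aperiodic automorphism $\alpha$ of $A$, such that $A \rtimes_\alpha \Z$ does not have cancellation of projections.
The crossed product is simple and stably finite, and has stable rank two.
\end{thrm}

\begin{proof}
We build towers $F^{(1)}=C,F^{(2)},\ldots$ and homomorphisms
\[
\Phi_l:F^{(l)} \to \M_{d_l}(F^{(l+1)}).
\]
Each $\Phi_l$ is either the canonical map of one polar step, with $d_l=1$, or a map
\begin{equation}\label{Phi}
\Phi_l(x)=\diag(x,\psi_0(x),\ldots,\psi_{Q-1}(x))
\end{equation}
given by Theorem \ref{connect}. In both cases $\Phi_l$ preserves locality, and
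$\Phi_l \circ \beta=\mathrm{Ad}(V_l) \circ \beta \circ \Phi_l$ for a permutation matrix $V_l$. Put
\[
R_l=\M_{d_1} \otimes \cdots \otimes \M_{d_{l-1}} \otimes F^{(l)}, \qquad
\alpha_l=\mathrm{Ad}(V_1 \otimes \cdots \otimes V_{l-1}) \otimes \beta.
\]
The maps $\mathrm{id} \otimes \Phi_l:R_l \to R_{l+1}$ are equivariant. Let $A_l$ be the quotient of $R_l$ by the
intersection of the kernels of its finite-dimensional representations. Every homomorphism from $R_l$ to a building
block factors through $A_l$, so $A_l \neq 0$ by Lemma \ref{rep}. The connecting maps and the automorphisms descend
to the $A_l$. Let $(A,\alpha)$ be the inductive limit.

It remains to say how the $\Phi_l$ are chosen. As soon as $R_l$ is defined, fix a countable dense set of local
elements of $R_l$. To each element $a$ of this set attach the following tasks, in which $a$ stands for its image at
the stage where the task is carried out:
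\begin{itemize}
\item for each $m \geq 1$, perform a polar step with the element $a$ and the tolerance $1/m$;
\item if $c=(a^*a-1/2)_+$ is nonzero in some finite-dimensional representation, apply Theorem \ref{connect} to $c$
and use the map (\ref{Phi}).
\end{itemize}
There are countably many tasks, and a diagonal enumeration carries out each of them at some stage.

The tasks of the first kind show that a dense set of elements of $A$ are limits of invertibles. So $A$ has stable
rank one. Let $x \in A_+$ have norm one, and choose one of our elements $a$ with $\|a^*a-x\|<1/2$ in $A$. Then
$c=(a^*a-1/2)_+$ is nonzero in $A$, hence at every stage, and $c \precsim x$. By Theorem \ref{connect}(ii), $x$
dominates a full projection. Thus $x$ generates $A$ as an ideal, and $\overline{xAx}$ contains a nonzero projection.
So $A$ is simple and has property (SP).

We use the same letters for elements of $C=R_1$ and their images in $A$. Then $\alpha(r_j)=r_{j+1}$, and
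$q_i:=r_i(1-r_{i+1})$ is equal to $\alpha^i(q)$.

\vspace{2mm}
\noindent
{\bf Claim:} In $A$ we have $q \neq 0$, and $p \not\precsim \bigoplus_{i \in I} q_i$ for every finite $I \subseteq \Z$.

\vspace{2mm}
\noindent
{\bf Proof of claim:}
Regard $R_l$ as an algebra of matrices over $F^{(l)}$. Up to a permutation of the basis, the map $C \to R_l$ has the form
$x \mapsto x \oplus \rho_l(x)$, the second summand being absent for $l=1$. We assert that for every finite $I$ there is
a finite $I'$ with
\begin{equation}\label{dominate}
\bigoplus_{i \in I} \rho_l(r_i) \precsim e_{F^{(l)}}(I').
\end{equation}
This is vacuous for $l=1$, and it is preserved by a polar step. If $\Phi_l$ is given by (\ref{Phi}), then
\[
\rho_{l+1}(x)=\rho_l(x) \oplus \bigoplus_s \psi_s(x \oplus \rho_l(x)).
\]
Taking $I' \supseteq I$ in (\ref{dominate}), we get
\[
\bigoplus_{i \in I} \rho_{l+1}(r_i) \precsim e_{F^{(l)}}(I') \oplus \bigoplus_s \psi_s(g_{F^{(l)}}(I')),
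\]
and Theorem \ref{connect}(iii) gives (\ref{dominate}) for $l+1$.

Suppose that $p \precsim \bigoplus_{i \in I} q_i$ in $A$. These are projections, so the same holds in some $A_l$.
Choose $I'$ as in (\ref{dominate}). Let $\pi$ be given by Lemma \ref{rep} for $F^{(l)}$, $I'$, and the character $\chi$ of
(\ref{step}). Applied entrywise to $R_l$, it factors through $A_l$. Since $\chi(p)=1$, $\chi(q_i)=0$, and $q_i \leq r_i$,
we obtain
\[
1 \precsim \pi(p \oplus \rho_l(p)) \precsim \bigoplus_{i \in I} \pi(q_i \oplus \rho_l(q_i))
\precsim \bigoplus_{i \in I} \pi(\rho_l(r_i)) \precsim \pi(e_{F^{(l)}}(I')).
\]
This contradicts (\ref{nounit}). Lemma \ref{rep}, applied to a character which is $1$ on $q$, shows that $q$ is a nonzero
projection in every $A_l$, and hence in $A$. The claim is proved.

\vspace{2mm}
If $\alpha^n$ were inner for some $n \neq 0$, then the projections $q_{nk}$, $k \in \Z$, would all be equivalent to $q$. By
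simplicity, finitely many of them would dominate $p$, contrary to the claim. So $\alpha$ is aperiodic, and
$B=A \rtimes_\alpha \Z$ is simple and stably finite by Proposition \ref{known}.

In $B$ we have $ur_0u^*=r_1$, so $r_0r_1 \oplus q$ is equivalent to $r_0r_1 \oplus p$. Suppose that $p$ were equivalent to $q$.
Then $\|v^*qv-p\|<1$ for some $v=\sum_{i \in I} u^{-i}v_i$ with $I$ finite and $v_i \in A$. Applying $\mathbb{E}$ gives
\[
\Big\| \sum_{i \in I} v_i^*q_iv_i-p \Big\|<1,
\]
whence $p \precsim \bigoplus_{i \in I} q_i$ in $A$. This contradicts the claim. So $B$ does not have cancellation, and
therefore does not have stable rank one. By (\ref{rieffel}), its stable rank is two.
\end{proof}

\section{Stable Rank One}

\begin{thrm}\label{stable}
Let $A$ be a simple separable unital C$^*$-algebra of stable rank one, and let $\alpha$ be an aperiodic automorphism
of $A$. Suppose that for every nonzero $c \in A_+$ there is $L \geq 1$ such that
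\begin{equation}\label{exhaust}
1 \precsim c \oplus \alpha(c) \oplus \cdots \oplus \alpha^{L-1}(c).
\end{equation}
Then $A \rtimes_\alpha \Z$ has stable rank one.
\end{thrm}

It is worth comparing this with the known routes to stable rank one for crossed products. The argument of \cite{OP}
uses Rokhlin towers of projections. That of \cite{AP} requires a centrally large subalgebra of stable rank one. One can
also deduce stable rank one from a stronger regularity property of the crossed product, such as $\mathcal{Z}$-stability
(\cite{Ro5}) or pureness (see \cite{ABMPS}). Theorem \ref{stable} uses no towers, no projections and no traces. Simplicity
already says that finitely many copies of $c$ dominate $1$, and (\ref{exhaust}) asks only that the copies can be replaced by
successive translates. Theorem \ref{main} shows that the hypothesis cannot be dropped.

The proof is an elimination procedure. It is related to the division argument behind (\ref{rieffel}), and to pole placement
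by feedback in linear control theory. As in Lemma \ref{eht}, one small vacant block is used over and over, to deal with an
arbitrary number of blocks of the same size.

For the rest of this section, $A$ and $\alpha$ are as in Theorem \ref{stable} and $B=A \rtimes_\alpha \Z$. We begin with the
choice of pivots.

\begin{lemma}\label{pivot}
Let $c,d \in A_+$ satisfy $dc=c$. Let $y \in \overline{cA}$, and let $Z$ be a row with entries in $\overline{cA}$. Then $(Z,y)$ is
a limit of rows $(y'K,y')$, where $y' \in \overline{cA}$ and $K$ has entries in $\overline{dA}$.
\end{lemma}

\begin{proof}
Choose $\eta \in A$ of small norm such that $1-d+y+\eta$ is invertible, and put
\[
t=(1-d+y+\eta)(1+\eta)^{-1}=1+(y-d)(1+\eta)^{-1}, \qquad K=t^{-1}Z.
\]
Since $K=Z-(y-d)(1+\eta)^{-1}K$ and $\overline{cA} \subseteq \overline{dA}$, the entries of $K$ lie in $\overline{dA}$.
Put $y'=f_\delta(c)t$. Then $y'K=f_\delta(c)Z$. Also $f_\delta(c)d=f_\delta(c)$, so $y' \to f_\delta(c)y$ as $\eta \to 0$.
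Now let $\delta \to 0$.
\end{proof}

Let $J$ be a closed right ideal of $B$. Denote by $G_n(J)$ the set of invertible $\gamma \in \M_{n+1}(B)$ such that the last
row of $\gamma-1$ has entries in $J$. This is a group. Let $\Omega_n(J)$ be the closure of the set of $n \times (n+1)$ matrices
obtained by deleting the last row from an element of $G_n(J)$. We write such matrices as $(x,v)$, with $x$ square and $v$ a
column. The set $\Omega_n(J)$ is invariant under right multiplication by $G_n(J)$, and under left multiplication by invertible
elements of $\M_n(B)$. Conjugation by $\diag(1_n,u)$ shows that
\begin{equation}\label{shift}
(x,v) \in \Omega_n(uJ) \ \Longrightarrow \ (x,vu) \in \Omega_n(J).
\end{equation}

\begin{lemma}\label{elim}
Let $c,d \in A_+$ be nonzero, with $dc=c$. Then $(x,0) \in \Omega_1(\overline{dB})$ for every $x \in B$.
\end{lemma}

\begin{proof}
Put $J_j=\overline{\alpha^j(d)B}$, so that $J_{j+1}=uJ_j$. Fix $n$. We first show, by induction on $L$ and for all $j$ at once,
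that $(1-bu,v) \in \Omega_n(J_j)$ whenever
\begin{equation}\label{factor}
(b,v)=\sum_{i=j}^{j+L-1} X_i\,(Z_i,y_i),
\end{equation}
where $X_i$ is a column of length $n$ over $A$ and $(Z_i,y_i)$ is a row of length $n+1$ over $\overline{\alpha^i(c)A}$.
For $L=0$ the matrix in question is $(1_n,0)$.

Let $L \geq 1$. Since $\Omega_n(J_j)$ is closed, Lemma \ref{pivot} allows us to assume that $Z_j=y_jK$, where $K$ has entries in
$\overline{\alpha^j(d)A}$. Put
\[
b'=b-vK=\sum_{i=j+1}^{j+L-1} X_i(Z_i-y_iK).
\]
Then $(b',b'\alpha(v))$ has the form (\ref{factor}) with $j+1$ and $L-1$ in place of $j$ and $L$. By induction and (\ref{shift}),
the matrix $(1-b'u,b'\alpha(v)u)$ lies in $\Omega_n(J_j)$. But
\[
(1-bu,\ v)
\left( \begin{array}{cc} 1_n & 0 \\ Ku & 1 \end{array} \right)
\left( \begin{array}{cc} 1_n & -v \\ 0 & 1 \end{array} \right)
=(1-b'u,\ b'\alpha(v)u),
\]
and both square matrices belong to $G_n(J_j)$. This completes the induction.

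Applying powers of $\alpha^L$ to (\ref{exhaust}) gives $1_n \precsim \bigoplus_{i=0}^{nL-1} \alpha^i(c)$. Hence
$1_n=\sum_i X_i\alpha^i(c)X_i^*$ for suitable columns $X_i$. Multiplying on the right by $(b,0)$, we see that $(b,0)$ has the form
(\ref{factor}) with $j=0$. Thus
\begin{equation}\label{linear}
(1-bu,0) \in \Omega_n(J_0) \ \textrm{ for all } b \in \M_n(A).
\end{equation}

Now let $x \in B$. We may assume that $x$ is a Laurent polynomial in $u$ whose lowest coefficient is invertible in $A$. After
multiplying on both sides by invertibles, we may assume that $x=1-\sum_{i=1}^n b_iu^i$ with $b_i \in A$. Let $b \in \M_n(A)$ have
first row $(b_1,\ldots,b_n)$, ones just below the diagonal, and zeros elsewhere. The lower right $(n-1) \times (n-1)$ block of $1-bu$
is unipotent, and its Schur complement is $x$. So $x \oplus 1_{n-1}$ is obtained from $1-bu$ by multiplication with invertibles, and
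(\ref{linear}) gives $(x \oplus 1_{n-1},0) \in \Omega_n(J_0)$.

Choose $\gamma \in G_n(J_0)$ whose first $n$ rows are close to $(x \oplus 1_{n-1},0)$. The block of $\gamma$ in rows and columns
$2,\ldots,n$ is close to $1_{n-1}$, hence invertible. Its Schur complement lies in $G_1(J_0)$, and has first row close to $(x,0)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{stable}]
By Proposition \ref{known}, $B$ is simple and finite. R\o rdam showed that in such an algebra every non-invertible element is a limit
of elements $wa$, where $w$ is unitary and $ea=ae=0$ for some positive $e$ of norm one (\cite[Proposition 3.2 and Lemma 3.5]{Ro1}).
It is enough to approximate such an element $a$ by invertibles.

By Proposition \ref{known} there is $c_0 \in A_+$ of norm one with $c_0 \precsim f_1(e)$. Choose $z \in \overline{f_1(e)B}$ with
$z^*z=f_{1/4}(c_0)$. Put
\[
c=f_1(c_0), \quad d=f_{1/2}(c_0), \quad J=\overline{dB},
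\]
\[
h=1-f_{1/4}(e), \quad s=a+f_{1/2}(e)-1.
\]
Then $dc=c \neq 0$, left multiplication by $z^*z$ is the identity on $J$, and
\begin{equation}\label{relations}
sz=0, \quad z^*s=0, \quad hz=0, \quad h(1+s)=a.
\end{equation}

By Lemma \ref{elim} there is $\gamma \in G_1(J)$ with first row $(1+s+\eta_1,\eta_2)$, where $\eta_1$ and $\eta_2$ are as small as we
please. Put
\[
\kappa=\left( \begin{array}{cc} 1+\eta_1 & \eta_2 \\ 0 & 1 \end{array} \right) \in G_1(J), \qquad N=\gamma\kappa^{-1}-1.
\]
The second row of $N$ has entries in $J$. Its first row is $(s\zeta_1,s\zeta_2)$, where $(\zeta_1,\zeta_2)=(1,0)\kappa^{-1}$ is close to
$(1,0)$. Let
\[
S=\left( \begin{array}{c} 1-zz^* \\ z^* \end{array} \right), \qquad T=(1,\ z).
\]
Since $z^*s=0$ and $(1-z^*z)J=0$, we have $STN=N$. So $1+S(TN)=\gamma\kappa^{-1}$ is invertible, and therefore $g=1+(TN)S$ is
invertible in $B$. As $hz=0$,
\[
hg=h+hs\big(\zeta_1(1-zz^*)+\zeta_2z^*\big).
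\]
By (\ref{relations}), this tends to $h+hs=a$ as $\eta_1,\eta_2 \to 0$. Since $h$ is positive, each $hg$ is a limit of invertibles, and
hence so is $a$.
\end{proof}

\begin{cor}\label{cases}
Let $A$ be a simple separable unital C$^*$-algebra of stable rank one, and let $\alpha$ be aperiodic. Then $A \rtimes_\alpha \Z$ has stable
rank one in each of the following cases:
\begin{enumerate}
\item[(i)] $A$ has finite radius of comparison, or has the corona factorization property;
\item[(ii)] some nonzero power of $\alpha$ is approximately inner;
\item[(iii)] $A$ has property {\rm (SP)}, and every orbit of $\alpha_*$ in $\mathrm{K}_0(A)$ is finite.
\end{enumerate}
\end{cor}

\begin{proof}
We verify (\ref{exhaust}). By simplicity there is $m$ with $1 \precsim c \otimes 1_m$, and then $1 \precsim \alpha^i(c) \otimes 1_m$ for
all $i$. So every normalised dimension function is at least $L/m$ on the right-hand side of (\ref{exhaust}). For large $L$ this suffices if the
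radius of comparison is finite. By \cite{OPR}, the corona factorization property implies that whenever $1 \precsim c_i \otimes 1_m$ for all
$i \geq 0$, some finite sum $c_0 \oplus \cdots \oplus c_{L-1}$ dominates $1$. This proves (i).

In case (ii), infinitely many of the $\alpha^i(c)$, $i \geq 0$, are Cuntz equivalent to $c$. In case (iii) we may replace $c$ by a nonzero
projection which it dominates, and the same is then true because $A$ has cancellation.
\end{proof}

Case (iii) strengthens the theorem of \cite{JOPT} on actions of $\Z$ from cancellation to stable rank one, while Theorem \ref{main} shows
that the hypothesis on $\mathrm{K}_0$ in that theorem cannot be removed. By \cite{EHT}, case (i) covers every aperiodic automorphism of every
simple unital AH algebra with diagonal maps and finite radius of comparison, whether or not the algebra has strict comparison. It also shows
that any further counterexample, nuclear or not, must fail the corona factorization property.

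\end{document}
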